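\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}
\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\bs}[1]{{\boldsymbol #1}}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\OO}{\mathcal O}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Lg}{Lg}

\title[A gas of concentrated vortex rings]{Time evolution of a gas of concentrated vortex rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider an ideal fluid, axisymmetric without swirl, whose vorticity consists of $N$ rings of thickness $\eps$ and circulation $1/N$, with $N$ proportional to $|\log\eps|$. In this regime self-induction and mutual interaction are of the same order. The cores are radially non-increasing and are placed independently at random. We prove that on any finite time interval, with probability tending to one, every ring stays localized and the vorticity converges to the solution of the Hall--Vinen--Bekarevich--Khalatnikov equation, that is, the Euler equation with a tension along the vortex lines. As a consequence, Delort's theorem on weak limits of planar flows with non-negative vorticity is false for axisymmetric flows.
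\end{abstract}

\maketitle

\section{Introduction and main result}
\label{sec:1}

This paper deals with an ideal fluid whose vorticity is carried by a very large number of thin coaxial rings. We let the number of rings diverge as their thickness vanishes, and we determine the resulting macroscopic equation. For planar vortices of one sign this would be the Euler equation again. Here it is not: the rings survive in the limit as a tension along the vortex lines.

An ideal fluid of unit density in $\bb R^3$, at rest at infinity, obeys
\begin{equation}
\label{euler}
\partial_t\bs u+(\bs u\cdot\nabla)\bs u+\nabla p=0\,,\qquad \nabla\cdot\bs u=0\,.
\end{equation}
For flows which are axisymmetric without swirl, let $x=(z,r)$ range in the half-plane $\Pi=\{r>0\}$, and let $u=(u_z,u_r)$. The vorticity $\bs\omega=\nabla\wedge\bs u$ has only the azimuthal component $\omega=\partial_zu_r-\partial_ru_z$. With $(w_1,w_2)^\perp=(w_2,-w_1)$, Eq.~\eqref{euler} becomes
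\begin{equation}
\label{axi}
\partial_t\omega+\dv(u\omega)=0\,,
\end{equation}
where
\begin{gather}
\label{BS}
u=\frac1r\nabla^\perp\Psi\,,\qquad \Psi(x)=\int\!\rmd x'\,S(x,x')\,\omega(x')\,,\\
\notag
S(x,x')=\frac{rr'}{2\pi}\int_0^\pi\!\rmd\theta\,\frac{\cos\theta}{\sqrt{|x-x'|^2+2rr'(1-\cos\theta)}}\,.
\end{gather}
The flow preserves the measure $r\,\rmd x$ and transports $\omega/r$. Bounded data with compact support in $\Pi$ give a unique global solution, which is smooth if the data are \cite{UY,Da}.

A ring of thickness $\eps$, radius $r$ and circulation $a/|\log\eps|$ travels with speed close to $a/(4\pi r)$. This was proved by Fraenkel \cite{Fr} for steady rings, and by Benedetto, Caglioti and Marchioro \cite{BCM00} for one ring with an arbitrary bounded core. Butt\`a and Marchioro \cite{BM}, whose paper is our starting point, proved it for $N$ rings and a short time. The restriction on the time was removed in \cite{BCM22} for rings of different radii, and a single ring is followed for all times in \cite{GJZ}. In this scaling a fixed number of rings do not interact in the limit. An interaction survives if their distances are small compared with their radii, and leads to leapfrogging: see \cite{DDMW,GHH} for special solutions, and \cite{BCM25,DHLM} for general cores on restricted time intervals. In all these works $N$ is fixed.

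We keep the scaling of \cite{BM} for each ring, but we take $N=|\log\eps|/a$ rings, so that the total circulation is one. Each ring should then be carried by the mean flow and, in addition, by its own induction. This suggests the equation
\begin{equation}
\label{limit}
\partial_t\omega+\dv(v\omega)=0\,,\qquad v=u+\frac\beta r\,e_1\,,\qquad \beta=\frac a{4\pi}\,,
\end{equation}
with $u$ given by \eqref{BS} and $e_1=(1,0)$. For $\omega\ge0$ this is the vorticity form of
\begin{equation}
\label{hvbk}
\partial_t\bs u+(\bs u\cdot\nabla)\bs u+\nabla p=\beta\,(\bs\omega\cdot\nabla)\frac{\bs\omega}{|\bs\omega|}\,,\qquad\nabla\cdot\bs u=0\,,
\end{equation}
the force being zero where $\bs\omega=0$. Eq.~\eqref{hvbk} is the Hall--Vinen--Bekarevich--Khalatnikov (HVBK) equation at zero temperature \cite{Ha,BK}, the standard continuum model for a dense bundle of vortex lines in a superfluid.

To our knowledge \eqref{hvbk} has not been derived from a fluid equation. The closest result we know is due to M\'enard \cite{Me}, who obtains the analogue of \eqref{limit} for the lake equations, starting from a system of ordinary differential equations for point vortices. For the planar Gross--Pitaevskii equation, mean-field limits are proved in \cite{JS} when $N$ grows much more slowly than $|\log\eps|$, and in \cite{Se,DS} when $N\gg|\log\eps|$.

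We now describe the initial data. Fix $a,M>0$ and let
\[
\eps=e^{-aN}\,,\qquad\text{so that}\qquad \frac1N=\frac a{|\log\eps|}\,.
\]
A \emph{profile} is a radial, non-increasing function $f\colon\bb R^2\to[0,M]$ with unit integral, supported in the closed unit disk. Given profiles $f_1,\dots,f_N$, which may depend on $N$, and points $\zeta^i=(z_i,r_i)\in\Pi$, we set
\begin{equation}
\label{data}
\omega_\eps(x,0)=\sum_{i=1}^N\omega_{i,\eps}(x,0)\,,\qquad \omega_{i,\eps}(x,0)=\frac{r}{N\eps^2}\,f_i\Big(\frac{\sqrt{r_i}\,(x-\zeta^i)}{\eps}\Big)\,.
\end{equation}
Each ring has circulation $1/N$. The factor $\sqrt{r_i}$ makes its volume independent of its position. We denote by $\omega_\eps(x,t)$ the solution of the Euler equation \eqref{axi}, and by $\omega_{i,\eps}(x,t)$ the part of it which comes from the $i$th ring.

Let $\omega_0=r g_0^2$, with $g_0\in C_c^\infty(\Pi)$, be a probability density. Eq.~\eqref{limit} has a global smooth solution $\omega(x,t)$ with this datum (Lemma \ref{lem:limit}), and we call $X_t$ the flow of $v$. We write $\Sigma(\zeta|\rho)$ for the disk of center $\zeta$ and radius $\rho$, and $\mc W_1$ for the Wasserstein distance of order one.

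\begin{theorem}
\label{thm:1}
Let the points $\zeta^1,\dots,\zeta^N$ in \eqref{data} be independent, with density $\omega_0$. For every $T>0$, the following holds with probability tending to one as $N\to\infty$.
\begin{itemize}
\item[(1)] There are curves $x_i(t)$, with $x_i(0)=\zeta^i$, such that for all $t\in[0,T]$ and $i\ne j$,
\[
\supp\omega_{i,\eps}(\cdot,t)\subset\Sigma(x_i(t)|\eps^{1/5})\,,\qquad |x_i(t)-x_j(t)|\ge N^{-5}\,.
\]
\item[(2)] The rings follow the characteristics of \eqref{limit},
\[
\frac1N\sum_{i=1}^N\,\sup_{t\in[0,T]}|x_i(t)-X_t(\zeta^i)|\le\frac{\log N}{\sqrt N}\,.
\]
\item[(3)] The Euler vorticity converges to the HVBK vorticity,
\[
\sup_{t\in[0,T]}\mc W_1\big(\omega_\eps(\cdot,t),\omega(\cdot,t)\big)\le\frac{(\log N)^2}{\sqrt N}\,.
\]
\end{itemize}
\end{theorem}

The time $T$ is arbitrary, and no smallness is required of $a$ or $\omega_0$. On the other hand, unlike \cite{BM}, we need radially non-increasing cores; see Section \ref{sec:5}.

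The theorem bears on a classical question about weak limits. Delort \cite{De91} proved that weak limits of planar Euler flows with locally bounded energy and non-negative vorticity of bounded mass solve the Euler equation. For axisymmetric flows he obtained only an alternative \cite{De92}: the approximating flows converge strongly, or their limit is not a solution; see also \cite{JX}. We know of no earlier sequence of exact solutions for which the second case occurs.

\begin{corollary}
\label{cor:1}
There are smooth global solutions $\bs u_n$ of \eqref{euler}, axisymmetric without swirl, with non-negative vorticity of total circulation one, such that for every $t\ge0$
\[
\bs u_n(t)\rightharpoonup\bs u(t)\ \text{ in }L^2(\bb R^3)\,,\qquad \frac12\|\bs u_n(t)\|_{L^2}^2\to\frac12\|\bs u(t)\|_{L^2}^2+\beta\int_{\bb R^3}|\bs\omega(t)|\,.
\]
The limit $\bs u$ is a smooth solution of \eqref{hvbk}. It is not a weak solution of \eqref{euler} on any time interval.
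\end{corollary}

The modulated energy method of \cite{Se} does not seem to apply here. The energy of a quantized vortex is bounded from below, while that of an Euler vortex is bounded from above. Hence the total energy does not prevent some cores from swelling while others gather. We argue instead in two steps.

As in \cite{BM}, we first study one ring in an external field. The closest of $N$ random points are at distance about $1/N$, so the external strain is at least of order $|\log\eps|$, which is too large for a Gronwall argument. We use instead two adiabatic invariants, one for the energy of the core and one for each fluid particle. It follows that the centers solve a Hamiltonian system up to errors of order $e^{-aN}$, times powers of $N$.

We then study this system with random data. We show that it has no very close encounters, that it amplifies errors at most by $\exp(N^{5/6})$, and that it converges to \eqref{limit}. Since $N^{5/6}\ll aN$, the fluid follows it.

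In Section \ref{sec:2} we state the two intermediate results and deduce Theorem \ref{thm:1} and Corollary \ref{cor:1}. They are proved in Sections \ref{sec:3} and \ref{sec:4}. Section \ref{sec:5} lists some open problems, and Appendix \ref{app:a} contains the proofs of three technical lemmas.

\section{Proof of the main result}
\label{sec:2}

\subsection{Preliminaries}

Constants $C$ do not depend on $N$ or on the profiles. We write $Z=\OO(Y)$ if $|Z|\le C|\log\eps|^pY$ for some such constants $C$ and $p$. \emph{Thus $\OO(\cdot)$ absorbs powers of $N$.} We set
\[
\Lg(d)=1+|\log d|\,,\qquad G(x)=-\frac1{2\pi}\log|x|\,,\qquad K=\nabla^\perp G\,.
\]

In the variables $y=(z,r^2/2)$, and with $q=\omega/r$, we have $\omega\,\rmd x=q\,\rmd y$. The fluid particles solve $\dot y=\nabla^\perp_y\Psi$, so that $q$ is transported by an area preserving flow. We use the same letter for a function in either set of variables. The velocity kernel is $H(x,x')=r^{-1}\nabla_x^\perp S(x,x')$.

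The next two lemmas are proved in Appendix \ref{app:a}.

\begin{lemma}
\label{lem:kernel}
There are smooth symmetric functions $A,B$ on $\Pi\times\Pi$ such that
\begin{equation}
\label{AB}
S=-\frac A{2\pi}\log|x-x'|+B\,,\qquad A(x,x)=r\,,\qquad B(x,x)=\frac r{2\pi}\big(\log(8r)-2\big)\,.
\end{equation}
On compact subsets of $\Pi$, with $d=|x-x'|$,
\begin{gather}
\label{Hb}
H=K(x-x')+H'\,,\qquad |H'|\le C\Lg(d)\,,\qquad|\nabla H'|\le C/d\,,\\
\label{Sb}
|\nabla^kS|\le C_k\,d^{-k}\quad(k\ge1)\,,\qquad|(\nabla_y+\nabla_{y'})S|\le C\Lg(d)\,.
\end{gather}
\end{lemma}

\begin{lemma}
\label{lem:limit}
Eq.~\eqref{limit} with datum $\omega_0=rg_0^2$ has a unique global smooth solution whose support stays in a compact subset of $\Pi$ on bounded time intervals. It is given by $\omega=rg^2$, where $g(X_t(x),t)=g_0(x)$.
\end{lemma}

We shall use the usual symmetrization. For any density $q$,
\begin{equation}
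\label{sym}
\iint\!\rmd y\,\rmd y'\,\nabla\varphi(y)\cdot\nabla_y^\perp S\;q(y)q(y')=\frac12\iint\!\rmd y\,\rmd y'\,S_\varphi(y,y')\,q(y)q(y')\,,
\end{equation}
where
\[
S_\varphi=\big(\nabla\varphi(y)-\nabla\varphi(y')\big)\cdot\nabla_y^\perp S+\nabla\varphi(y')\cdot(\nabla_y^\perp+\nabla^\perp_{y'})S\,.
\]
By \eqref{Sb}, on a convex compact set,
\begin{equation}
\label{symb}
|S_\varphi|\le C\big(\|\nabla^2\varphi\|_\infty+\|\nabla\varphi\|_\infty\Lg(d)\big)\,.
\end{equation}
Moreover, if $0\le q\le M\eps^{-2}$ is supported in a fixed bounded set and has mass $m$, then on bounded sets
\begin{equation}
\label{pot}
\int\!\rmd y'\,\Lg(|y-y'|)\,q(y')=\OO(m+\eps^2)\,,\qquad\int\!\rmd y'\,\frac{q(y')}{|y-y'|}\le C\frac{\sqrt m}{\eps}\,.
\end{equation}
These follow by splitting the integrals at $|y-y'|=\eps^2$ and at $|y-y'|=\eps\sqrt m$, respectively.

\subsection{The reduced system}

We consider one ring of unit circulation in an external flow with stream function $\Phi(y,t)$. The density $q$ is transported by
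\begin{equation}
\label{red}
\dot y=\nabla^\perp(\Psi+\Phi)\,,\qquad \Psi(y,t)=\int\!\rmd y'\,S(y,y')\,q(y',t)\,.
\end{equation}
Initially $q=\eps^{-2}f(\sqrt{r_*}(x-\zeta^*)/\eps)$, where $f$ is a profile and $\zeta^*=(z_*,r_*)$. We define the center of mass, the radius, and coordinates adapted to the ring,
\begin{equation}
\label{xi}
b=\int\!\rmd y\,y\,q\,,\qquad R=\sqrt{2b_2}\,,\qquad \xi=\Big(\sqrt R\,(y_1-b_1),\frac{y_2-b_2}{\sqrt R}\Big)\,.
\end{equation}
We also need a corrected center,
\begin{equation}
\label{c}
c=b+\frac P{2R^2}\,e_1\,,\qquad P=\int\!\rmd y\,\xi_1\xi_2\,q\,.
\end{equation}

\begin{assumption}
\label{ass:1}
Let $\ell=\eps^{1/4}$ and $T_1\le1$. For $t\in[0,T_1]$ the point $b(t)$ lies in a fixed compact subset of $\Pi$, and the following holds.
\begin{itemize}
\item[(a)] $|\xi|\le\ell$ on the support of $q(\cdot,t)$.
\item[(b)] For $|\xi|\le3\ell$, the function $\Phi$ is $C^1$, and $\nabla\Phi$, $\nabla^2\Phi$, $\nabla\partial_t\Phi$ are continuous and $\OO(1)$.
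\end{itemize}
\end{assumption}

\begin{theorem}
\label{thm:2}
Under Assumption \ref{ass:1}, if $\eps$ is small enough, then for all $t\in[0,T_1]$:
\begin{itemize}
\item[(1)] $|\xi|\le\ell/2$ on the support of $q(\cdot,t)$, and $\int\!\rmd y\,|y-c|\,q\le C\eps$;
\item[(2)] with $\kappa_f=\log8-\frac12-\iint\!\rmd\eta\,\rmd\eta'\,f(\eta)f(\eta')\log|\eta-\eta'|$,
\[
\dot c=\nabla^\perp\Phi(c,t)+\frac{|\log\eps|+\frac32\log R+\kappa_f}{4\pi R}\,e_1+\OO(\eps)\,.
\]
\end{itemize}
\end{theorem}

For a uniform core, the self-induced speed in item (2) is the one given by Kelvin's formula.

\subsection{The system of $N$ circles}

Theorem \ref{thm:2} leads to the following form of Dyson's equations \cite{Dy} for $\bs x=(x_1,\dots,x_N)$,
\begin{equation}
\label{ode}
\dot x_i=V_i(\bs x):=\frac1N\sum_{j\ne i}H(x_i,x_j)+\Big(\frac\beta{r}+\frac{w_i(r)}N\Big)\Big|_{x=x_i}e_1\,,\qquad x_i(0)=\zeta^i\,,
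\end{equation}
where $w_i(r)=(\frac32\log r+\kappa_{f_i})/(4\pi r)$. The constants $\kappa_{f_i}$ are bounded in terms of $M$.

\begin{theorem}
\label{thm:3}
Let the points $\zeta^i$ be independent, with density $\omega_0$, and let $T>0$. With probability tending to one, the solution of \eqref{ode} exists on $[0,T]$, satisfies $x_i(t)\in\supp\omega(\cdot,t)$, and has the following properties.
\begin{itemize}
\item[(1)] $|x_i(t)-x_j(t)|\ge N^{-5}$ for $i\ne j$ and $t\in[0,T]$.
\item[(2)] Every solution of $\dot{\bs h}=DV(\bs x(t))\bs h$ satisfies $|\bs h(t)|\le\exp(N^{5/6})\,|\bs h(t')|$ for $0\le t'\le t\le T$.
\item[(3)] $N^{-1}\sum_i\sup_{t\in[0,T]}|x_i(t)-X_t(\zeta^i)|\le N^{-1/2}\log N$.
\end{itemize}
\end{theorem}

\subsection{Proof of Theorem \ref{thm:1}}

Fix an initial configuration for which the conclusions of Theorem \ref{thm:3} hold. Let $q_i=N\omega_{i,\eps}/r$, which has unit mass. Define $b_i$, $c_i$ and the coordinates $\xi^i$ from $q_i$ as in \eqref{xi} and \eqref{c}. Let $\bs c$ be the vector of the points $c_i$, expressed in the variables $x$.

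Let $T_\eps$ be the largest time in $[0,T]$ up to which
\begin{equation}
\label{boot}
|\xi^i|\le\ell\ \text{ on }\supp q_i\ \text{ for all }i\,,\qquad|\bs c-\bs x|\le\eps^{1/2}\,.
\end{equation}
At time zero the supports have diameter at most $C\eps$ and $|\bs c-\bs x|=\OO(\eps)$, so $T_\eps>0$. Up to time $T_\eps$ the supports lie in a fixed compact set, at mutual distances at least $N^{-5}/2$.

In the time variable $\tau=t/N\le1$, the density $q_i$ solves the reduced system with
\[
\Phi_i(y,\tau)=\sum_{j\ne i}\int\!\rmd y'\,S(y,y')\,q_j(y',\tau)\,.
\]
By \eqref{Sb}, $\nabla\Phi_i$ and $\nabla^2\Phi_i$ are $\OO(1)$ for $|\xi^i|\le3\ell$. To bound $\partial_\tau\nabla\Phi_i$, let $\varphi$ be a component of $\nabla_yS(y,\cdot)$. Its first and second derivatives are $\OO(1)$ on $\{|\xi^j|\le\ell\}$, and
\[
\frac{\rmd}{\rmd\tau}\int\!\rmd y'\,\varphi\,q_j=\frac12\iint S_\varphi\,q_jq_j+\int\!\rmd y'\,\nabla\varphi\cdot\nabla^\perp\Phi_j\,q_j=\OO(1)
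\]
by \eqref{sym}--\eqref{pot}. Hence Assumption \ref{ass:1} holds for every ring, with uniform constants.

Item (1) of Theorem \ref{thm:2} improves the first bound in \eqref{boot} to $\ell/2$. It also gives
\[
\nabla^\perp\Phi_i(c_i)=\sum_{j\ne i}\nabla_y^\perp S(c_i,c_j)+\OO(\eps)\,.
\]
We return to the variables $x$ and $t$ and use $|\log\eps|=aN$. Item (2) then reads $\dot{\bs c}=V(\bs c)+\OO(\eps)$.

The second derivatives of $V$ are $\OO(1)$ within distance $\eps^{1/2}$ of $\bs x(t)$. Therefore $\bs h=\bs c-\bs x$ satisfies
\[
\dot{\bs h}=DV(\bs x)\bs h+\OO(\eps)\,,\qquad\bs h(0)=\OO(\eps)\,.
\]
By Duhamel's formula and item (2) of Theorem \ref{thm:3}, for $N$ large,
\[
|\bs h(t)|\le\exp(N^{5/6})\,\OO(\eps)\le\eps^{2/3}\qquad\forall\,t\in[0,T_\eps]\,.
\]
Both bounds in \eqref{boot} are thus improved, and $T_\eps=T$ by continuity. Items (1) and (2) of Theorem \ref{thm:1} follow.

For item (3), let $\nu_N=N^{-1}\sum_i\delta_{\zeta^i}$. The map $X_t$ is Lipschitz on $\supp\omega_0$ and carries $\omega_0$ to $\omega(\cdot,t)$. Hence
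\[
\mc W_1\big(\omega_\eps(\cdot,t),\omega(\cdot,t)\big)\le\eps^{1/5}+\frac{\log N}{\sqrt N}+C\,\mc W_1(\nu_N,\omega_0)\,.
\]
For a compactly supported law in the plane, the expectation of $\mc W_1(\nu_N,\omega_0)$ is at most $CN^{-1/2}\log N$ \cite[Theorem 1]{FG}. Markov's inequality concludes the proof. \qed

\begin{proof}[Proof of Corollary \ref{cor:1}]
Take all the $f_i$ equal to one smooth profile. The kinetic energy is $\pi\iint S\,\omega_\eps\omega_\eps$ and is conserved. If the points $\zeta^i$ are $N^{-5}$ apart, by \eqref{AB} it equals
\[
\frac\pi{N^2}\sum_{i\ne j}S(\zeta^i,\zeta^j)+\frac{|\log\eps|}{2N^2}\sum_ir_i+o(1)\,.
\]
By the law of large numbers, this converges in probability to the value at time zero of
\[
\pi\iint S\,\omega\,\omega+2\pi\beta\int\!\rmd x\,r\,\omega=\frac12\|\bs u\|_{L^2}^2+\beta\int_{\bb R^3}|\bs\omega|\,.
\]
The latter quantity is conserved by \eqref{limit}, because $v=r^{-1}\nabla^\perp(\Psi+\beta r)$.

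For each $n$ we can therefore choose $N\ge n$ and a configuration such that Theorem \ref{thm:1} holds with $T=n$ and the energy is within $1/n$ of its limit. The velocities are bounded in $L^2$ and the vorticities converge, so $\bs u_n(t)\rightharpoonup\bs u(t)$. If $\bs u$ solved \eqref{euler} on some interval, then $\omega$ would solve both \eqref{axi} and \eqref{limit}. This forces $\partial_z\omega=0$, which is impossible for a probability density.
\end{proof}

\section{Proof of Theorem \ref{thm:2}}
\label{sec:3}

The map $y\mapsto\xi$ is affine and preserves areas. We may thus regard $q$, $S$ and $\Psi$ as functions of $\xi$, and \eqref{sym}--\eqref{pot} remain valid. In this section $d=|\xi-\xi'|$, $\varrho=|\xi|+|\xi'|$, and $\vartheta$ is the polar angle of $\xi-\xi'$. We set
\[
F(R)=\frac R{2\pi}\Big(\frac32\log R+\log8-2\Big)\,.
\]
We start from an expansion of the kernel, proved in Appendix \ref{app:a}.

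\begin{lemma}
\label{lem:local}
For $\varrho$ small,
\begin{equation}
\label{S1}
S=R\,G(\xi-\xi')+F(R)+S_1(\xi,\xi';R)\,,
\end{equation}
where $S_1$ is symmetric and
\begin{equation}
\label{S1b}
\begin{gathered}
|S_1|+|\partial_RS_1|+d\,|\nabla S_1|+d^2|\nabla^2S_1|\le C\varrho\Lg(d)\,,\\
|(\nabla_\xi+\nabla_{\xi'})S_1|\le C\Lg(d)\,.
\end{gathered}
\end{equation}
Moreover,
\begin{equation}
\label{DS}
\Big|(\partial_{y_2}+\partial_{y_2'})S-\frac1R\Big(G(\xi-\xi')+F'(R)-\frac{\cos2\vartheta}{4\pi}\Big)\Big|\le C\varrho\Lg(d)\,.
\end{equation}
\end{lemma}

We introduce the first moment, the planar energy, and the anisotropy of the core,
\[
J=\int\!\rmd\xi\,|\xi|\,q\,,\qquad\mc E=\frac12\iint G(\xi-\xi')\,q\,q\,,\qquad\alpha=\iint\cos2\vartheta\;q\,q\,.
\]
By \eqref{pot} and Assumption \ref{ass:1},
\begin{equation}
\label{basic}
\mc E=\OO(1)\,,\qquad\iint\varrho\Lg(d)\,q\,q=\OO(J)\,,\qquad|P|\le\ell J\,.
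\end{equation}

The velocity of the center of mass depends on $\alpha$, which may oscillate on the time scale of the core. The correction in \eqref{c} removes this dependence.

\begin{lemma}
\label{lem:center}
We have
\begin{equation}
\label{cdot}
\dot c=\nabla^\perp\Phi(c,t)+\frac1R\Big(\mc E+\frac12F'(R)\Big)e_1+\OO(J)\,.
\end{equation}
In particular $\dot c=\OO(1)$ and $\dot R=\OO(1)$.
\end{lemma}

\begin{proof}
We apply \eqref{sym} with $\varphi=y_1$ and $\varphi=y_2$. Since $(\partial_{y_1}+\partial_{y_1'})S=0$, Eqs.~\eqref{DS} and \eqref{basic} give
\begin{equation}
\label{bdot}
\dot b=\nabla^\perp\Phi(c,t)+\frac1R\Big(\mc E+\frac12F'(R)-\frac\alpha{8\pi}\Big)e_1+\OO(J)\,.
\end{equation}
Thus $\dot b$ and $\dot R$ are $\OO(1)$, and the fluid particles satisfy $\dot\xi=\nabla_\xi^\perp\Psi+\OO(1)$.

Next we apply \eqref{sym} with $\varphi=\xi_1\xi_2$ and insert \eqref{S1}. By \eqref{S1b} and \eqref{basic}, the contribution of $S_1$ is $\OO(J)$. Since $(\xi_2\partial_2-\xi_1\partial_1)G(\xi)=(\xi_1^2-\xi_2^2)/(2\pi|\xi|^2)$, we obtain
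\[
\dot P=\frac{R\,\alpha}{4\pi}+\OO(J)\,,\qquad\text{hence}\qquad\frac{\rmd}{\rmd t}\frac P{2R^2}=\frac\alpha{8\pi R}+\OO(J)\,.
\]
Adding this to \eqref{bdot} gives \eqref{cdot}.
\end{proof}

The first adiabatic invariant is $\mc E$. Let $\bar J=\max_{[0,T_1]}J$.

\begin{lemma}
\label{lem:energy}
For $t\in[0,T_1]$ we have $\mc E(t)-\mc E(0)=\OO(\bar J)$.
\end{lemma}

\begin{proof}
Let $E=\frac12\iint S\,q\,q$. By \eqref{red}, $\dot E=\int\nabla\Psi\cdot\nabla^\perp\Phi\;q$, so that
\[
\frac{\rmd}{\rmd t}\Big(E+\int\Phi\,q\Big)=\int\partial_t\Phi\;q=\partial_t\Phi(c,t)+\OO(J)\,.
\]
The second component of \eqref{cdot} is $R\dot R=-\partial_1\Phi(c,t)+\OO(J)$. Using this and \eqref{cdot} again,
\[
\frac{\rmd}{\rmd t}\Phi(c,t)=\partial_t\Phi(c,t)-\dot R\Big(\mc E+\frac12F'(R)\Big)+\OO(J)\,.
\]
Therefore
\[
Z:=E+\int\Phi\,q-\Phi(c,t)-\frac12F(R)\qquad\text{satisfies}\qquad\dot Z=\dot R\,\mc E+\OO(J)\,.
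\]
On the other hand, $Z=R\,\mc E+\OO(J)$ by \eqref{S1}. It follows that $\frac{\rmd}{\rmd t}(Z/R)=\OO(J)$. Since $Z/R=\mc E+\OO(J)$ and $T_1\le1$, the lemma is proved.
\end{proof}

Let $q^*(\xi)=\eps^{-2}f(\xi/\eps)$, and let $\mc E^*$ be its planar energy. We now use that the initial core almost maximizes $\mc E$ among its rearrangements. Concentration is deduced from the energy in \cite{Tu,BCM00}, and nearly circular planar cores are treated in this way in \cite{Mey}.

\begin{lemma}
\label{lem:moment}
For $\eps$ small and $t\in[0,T_1]$ we have $J\le C\eps$ and $\mc E=\mc E^*+\OO(\eps)$.
\end{lemma}

\begin{proof}
At time zero the superlevel sets of $q$ are disks centered at $\zeta^*$. Their measure with respect to $\rmd y=r\,\rmd x$ is $r_*$ times their area. Hence $q^*$ is the symmetric decreasing rearrangement of $q(\cdot,0)$, and so of $q(\cdot,t)$ for every $t$.

On the initial support, the ratios $r/r_*$ and $|\xi-\xi'|/(\sqrt{r_*}|x-x'|)$ differ from one by at most $C\eps$. Thus $\mc E(0)=\mc E^*+\OO(\eps)$. By Lemma \ref{lem:energy},
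\begin{equation}
\label{def}
\mc E^*-\mc E(t)=\OO(\eps+\bar J)\,.
\end{equation}

Write $G(\xi)=G_1(\xi)-\frac1{2\pi}\log^+(|\xi|/2\eps)$. The function $G_1$ is radial, non-increasing, constant for $|\xi|\ge2\eps$, and equal to $G$ for $|\xi|\le2\eps$. The support of $q^*$ has diameter at most $2\eps$. So the Riesz rearrangement inequality \cite[Theorem 3.7]{LL} gives $\frac12\iint G_1\,q\,q\le\mc E^*$, that is,
\[
\frac1{4\pi}\iint\log^+\Big(\frac d{2\eps}\Big)\,q\,q\le\mc E^*-\mc E\,.
\]
Since $\int\xi\,q=0$, and $d\le2\ell$ on the support,
\[
J\le\iint d\;q\,q\le6\eps+2\ell\iint_{d>6\eps}q\,q\le6\eps+8\pi\ell\,(\mc E^*-\mc E)\,.
\]
Together with \eqref{def} this yields $\bar J\le6\eps+\OO(\ell\eps+\ell\bar J)$. Hence $\bar J\le7\eps$ for $\eps$ small, and \eqref{def} gives the second claim.
\end{proof}

We have $4\pi(\mc E^*+\frac12F'(R))=|\log\eps|+\frac32\log R+\kappa_f$. Lemmas \ref{lem:center} and \ref{lem:moment} therefore prove item (2) of Theorem \ref{thm:2}, as well as the integral bound in item (1). We write item (2) in the form
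\[
\dot c=\mc V(t)+\OO(\eps)\,,\qquad\mc V=\nabla^\perp\Phi(c,t)+\frac1R\Big(\mc E^*+\frac12F'(R)\Big)e_1\,,
\]
and note that $\mc V$ and $\dot{\mc V}$ are $\OO(1)$.

It remains to bound the support. The distance of a particle from the center is not a good quantity, because the ring moves fast with respect to the surrounding fluid. We replace it by the stream function of a circular filament in the moving frame, which is the second adiabatic invariant.

Let $\eta$ be defined as $\xi$, with $c$ in place of $b$. Then $|\eta-\xi|\le C\ell\eps$ and $\int|\eta|\,q\le C\eps$. Since $c_2=b_2$ and $S$ is invariant under translations along the axis, Lemma \ref{lem:local} holds in the variables $\eta$. The fluid particles satisfy
\[
\dot\eta=\nabla_\eta^\perp(\Psi+\mc H)+\OO(\eps)\,,
\]
where
\[
\mc H(\eta,t)=\Phi(y,t)-\Phi(c,t)-\mc V_1\,(y_2-c_2)+\mc V_2\,(y_1-c_1)+\frac{\mc V_2}{2R^2}\,\eta_1\eta_2\,.
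\]
The last term accounts for the variation of $R$. For $|\eta|\le2\ell$, the functions $\nabla\mc H$ and $\nabla^2\mc H$ are $\OO(1)$, while $\mc H$ and its time derivative at fixed $\eta$ are $\OO(|\eta|)$. Define
\[
\Theta(\eta,t)=\log|\eta|-\frac{2\pi}R\big(S_1(\eta,0;R)+\mc H(\eta,t)\big)\,.
\]
By \eqref{S1b}, in the annulus $4^{-14}\ell\le|\eta|\le2\ell$,
\begin{equation}
\label{Theta}
\Theta=\log|\eta|+\OO(\ell)\,,\quad\partial_t\Theta=\OO(\ell)\,,\quad\nabla\Theta=\OO(\ell^{-1})\,,\quad\nabla^2\Theta=\OO(\ell^{-2})\,.
\end{equation}
By \eqref{S1}, we have $\dot\eta=-\frac R{2\pi}\nabla^\perp\Theta+w+\OO(\eps)$, with
\begin{equation}
\label{w}
w(\eta,t)=\int\!\rmd\eta'\,\big[\nabla_\eta^\perp S(\eta,\eta')-\nabla_\eta^\perp S(\eta,0)\big]\,q(\eta',t)\,.
\end{equation}
Hence, along a trajectory in that annulus,
\begin{equation}
\label{dTheta}
\frac{\rmd}{\rmd t}\Theta=\nabla\Theta\cdot w+\OO(\ell)\,.
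\end{equation}

We can now run the iteration of \cite{MP,BM} with cutoffs which are functions of $\Theta$. Twelve steps suffice.

\begin{proposition}
\label{prop:mass}
Let $\ell_n=4^{n-14}\ell$ and $m_n=\max_{t\in[0,T_1]}\int_{|\eta|>\ell_n}q$. Then $m_{12}=\OO(\ell^{12})$.
\end{proposition}

\begin{proof}
Let $\chi\colon\bb R\to[0,1]$ be smooth, equal to $0$ below $\log\frac32$ and to $1$ above $\log3$. For $0\le n\le11$ set $\chi_n=\chi(\Theta-\log\ell_n)$ if $|\eta|\ge\ell_n$, and $\chi_n=0$ otherwise. By \eqref{Theta}, $\chi_n$ vanishes near $|\eta|=\ell_n$ and equals $1$ for $|\eta|\ge\ell_{n+1}$. Moreover $\nabla\chi_n=\OO(\ell^{-1})$ and $\nabla^2\chi_n=\OO(\ell^{-2})$.

The quantity $\mu_n(t)=\int\chi_n\,q$ vanishes at $t=0$, and by \eqref{dTheta}
\[
\dot\mu_n=\int\!\rmd\eta\,\nabla\chi_n\cdot w\;q+\OO(\ell\,m_n)\,.
\]
We insert \eqref{w} and split the integral in $\eta'$. Recall that $\eps=\ell^4$.

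If $|\eta'|\le\ell_n/2$, the bracket in \eqref{w} is at most $C|\eta'|/\ell^2$ by \eqref{Sb}. This part contributes $\OO(\eps\ell^{-3}m_n)$.

The region $|\eta'|>\ell_n/2$ carries a mass at most $C\eps/\ell$, by Chebyshev's inequality. There the term $\nabla^\perp S(\eta,0)$ contributes $\OO(\eps\ell^{-3}m_n)$. The remaining term is the left side of \eqref{sym}, with $\varphi=\chi_n$ and $q$ restricted to $\{|\eta|>\ell_n/2\}$. The kernel $S_{\chi_n}$ vanishes unless one of its arguments lies in $\{|\eta|>\ell_n\}$. By \eqref{symb} and \eqref{pot}, this term is $\OO(\ell^{-2}\,m_n\,\eps/\ell)$.

Altogether $\dot\mu_n=\OO(\ell\,m_n)$, so $m_{n+1}\le\max_t\mu_n=\OO(\ell\,m_n)$. Since $m_0\le1$, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
Only the bound on the support is left. Let $\ell/8\le|\eta|\le\ell/4$. We split \eqref{w} at $|\eta'|=\ell_{12}=\ell/16$. By \eqref{Sb}, \eqref{pot} and Proposition \ref{prop:mass},
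\[
|w|\le C\Big(\frac\eps{\ell^2}+\frac{\sqrt{m_{12}}}\eps+\frac{m_{12}}\ell\Big)=\OO(\ell^2)\,.
\]
By \eqref{dTheta}, $\frac{\rmd}{\rmd t}\Theta=\OO(\ell)$ for any particle in this annulus. To cross it, a particle would have to increase $\Theta$ by $\log2+\OO(\ell)$. This is impossible in a time $T_1\le1$ if $\eps$ is small. The support starts in $\{|\eta|\le C\eps\}$, so it remains in $\{|\eta|\le\ell/4\}\subset\{|\xi|\le\ell/2\}$.
\end{proof}

\section{Proof of Theorem \ref{thm:3}}
\label{sec:4}

In this section $q=\omega/r=g^2$ refers to the solution of \eqref{limit}, and we fix a compact rectangle in $\Pi$ which contains its support for $t\le T$. We denote by $\bb P$ and $\bb E$ the probability and the expectation over the initial points. We denote by $\bb E_t$ the expectation when $x_1,\dots,x_N$ are independent with density $\omega(\cdot,t)$. Finally, $d_{ij}=|x_i-x_j|$.

The system \eqref{ode} preserves the measure $\prod_ir_i\,\rmd x_i$, where $r_i$ now denotes the second coordinate of $x_i$. It also conserves an energy $N^{-1}\sum_{i<j}S(x_i,x_j)+\sum_i\mc U_i(r_i)$, with $\mc U_i$ smooth. Hence, for fixed $N$, no collision occurs while the points stay in the rectangle.

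We show that, outside an event of small probability, the law of $\bs x(t)$ is dominated by a constant times the product law. The use of Liouville's theorem to exclude close encounters goes back to D\"urr and Pulvirenti \cite{DP}. The double cancellation in the next lemma is the one exploited by Jabin and Wang \cite{JW}, and degenerate $U$-statistics were used for mean-field systems in \cite{ST}.

Since $q$ is transported by $v$, along a solution of \eqref{ode} we have
\begin{equation}
\label{U}
\frac{\rmd}{\rmd t}\sum_i\log q(x_i,t)=U_t(\bs x):=\sum_i\nabla\log q(x_i,t)\cdot\big(V_i(\bs x)-v(x_i,t)\big)\,.
\end{equation}

\begin{lemma}
\label{lem:U}
There are $C,s>0$ such that, for all $t\in[0,T]$ and $\Lambda>0$,
\[
\sup_N\bb E_tU_t^2\le C\,,\qquad\limsup_{N\to\infty}\,\bb E_t\big(|U_t|-\Lambda\big)_+\le Ce^{-s\Lambda}\,.
\]
\end{lemma}

\begin{proof}
Let $\phi_0(x,x')=\nabla\log q(x)\cdot(H(x,x')-u(x))$, and let $\phi$ be its symmetric part. Then
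\[
U_t=\frac1N\sum_{i\ne j}\phi(x_i,x_j)+\frac1N\sum_i\nabla\log q(x_i)\cdot\big(w_i(r_i)e_1-u(x_i)\big)\,.
\]
If $\dv(rY)=0$, then $\int\omega\,\nabla\log q\cdot Y=\int r\,\nabla q\cdot Y=0$. This applies to $Y=u$, to $Y=w_i(r)e_1$, and to $Y=H(\cdot,x')$. Also $\int\omega\,|\nabla\log q|^2=4\int r|\nabla g|^2\le C$.

It follows that the second sum tends to zero in $L^2$, and that $\int\phi_0(x,x')\,\omega(x)\,\rmd x=0$. By \eqref{BS} we also have $\int\phi_0(x,x')\,\omega(x')\,\rmd x'=0$. So $\phi$ has zero mean in each variable.

By \eqref{Hb} and the oddness of $K$,
\[
|g(x)g(x')\phi(x,x')|\le\big|K(x-x')\cdot\big(g(x')\nabla g(x)-g(x)\nabla g(x')\big)\big|+C\Lg(|x-x'|)\,.
\]
The first term on the right is bounded, because $g$ is smooth. Hence the norm of $\phi$ in $L^2(\omega\otimes\omega)$ is at most some $C_*$, uniformly for $t\le T$. The first sum in $U_t$ then has second moment at most $2C_*^2$.

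We now use the limit theorem for degenerate $U$-statistics \cite[Section 5.5.2]{Ser}. If $\phi$ is symmetric, square integrable, and has zero mean in each variable, then $N^{-1}\sum_{i\ne j}\phi(x_i,x_j)$ converges in law to
\[
U_\infty=\sum_k\lambda_k(Z_k^2-1)\,.
\]
Here the $Z_k$ are independent standard Gaussians, and the $\lambda_k$ are the eigenvalues of the integral operator with kernel $\phi$, so that $\sum_k\lambda_k^2\le C_*^2$.

For $|\lambda|\le1/4$, the mean of $e^{\lambda(Z_k^2-1)}$ is at most $e^{2\lambda^2}$. With $s=1/(4C_*)$, the mean of $e^{s|U_\infty|}$ is therefore at most $2e^{1/8}$. The bound on the second moments allows us to pass to the limit in $\bb E_t(|U_t|-\Lambda)_+$, and the claim follows.
\end{proof}

\begin{proposition}
\label{prop:transfer}
Let $\mc F_N(\bs x,t)\ge0$ satisfy $\bb E_t\mc F_N\le\gamma_N$ for all $t\in[0,T]$, and let $\Lambda_N\to\infty$. With probability tending to one, the solution of \eqref{ode} exists on $[0,T]$, satisfies $q(x_i(t),t)>0$ for all $i$ and $t$, and
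\[
\int_0^T\!\rmd t\,\mc F_N(\bs x(t),t)\le\Lambda_N\gamma_N\,.
\]
\end{proposition}

\begin{proof}
Almost surely the initial points are distinct and lie in $\{q(\cdot,0)>0\}$. The solution exists as long as all the $q(x_i(t),t)$ are positive. Let $\tau_\Lambda$ be the first time in $[0,T]$ at which $\int_0^t\rmd t'\,|U_{t'}(\bs x(t'))|$ reaches $\Lambda$, with $\tau_\Lambda=\infty$ if there is none. Since $q$ is bounded, \eqref{U} shows that no $q(x_i(t),t)$ can vanish before $\tau_\Lambda$.

On $\{\tau_\Lambda>t\}$, Eq.~\eqref{U} gives $\prod_iq(x_i(0),0)\le e^\Lambda\prod_iq(x_i(t),t)$. By Liouville's theorem, for every $\mc F\ge0$,
\begin{equation}
\label{dom}
\bb E\big[\mathbf 1_{\{\tau_\Lambda>t\}}\,\mc F(\bs x(t))\big]\le e^\Lambda\,\bb E_t\mc F\,.
\end{equation}

Let $\Lambda\ge1$ and $0\le t_0<t_1\le T$, with $t_1-t_0\le s/8$. If $\tau_\Lambda>t_0$ and $\tau_{2\Lambda}\le t_1$, then the integral of $|U_t|$ over $[t_0,\tau_{2\Lambda}]$ is at least $\Lambda$. Consequently the integral of $(|U_t|-4\Lambda/s)_+$ over the same interval is at least $\Lambda/2$. By Markov's inequality and \eqref{dom},
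\[
\bb P(\tau_\Lambda>t_0\,,\ \tau_{2\Lambda}\le t_1)\le\frac2\Lambda\,e^{2\Lambda}\int_{t_0}^{t_1}\!\rmd t\;\bb E_t\Big(|U_t|-\frac{4\Lambda}s\Big)_+\,.
\]
By Lemma \ref{lem:U}, the upper limit of the right side as $N\to\infty$ is at most $Ce^{-2\Lambda}$. We cover $[0,T]$ by $n=\lceil8T/s\rceil$ such intervals, doubling $\Lambda$ at each step. This gives $\limsup_N\bb P(\tau_{2^n\Lambda}\le T)\le Cne^{-2\Lambda}$, and so
\[
\lim_{\Lambda\to\infty}\limsup_{N\to\infty}\bb P(\tau_\Lambda\le T)=0\,.
\]

Finally, by \eqref{dom} and Markov's inequality, the conclusion of the proposition fails with probability at most $\bb P(\tau_\Lambda\le T)+e^\Lambda T/\Lambda_N$. We let $N\to\infty$ and then $\Lambda\to\infty$.
\end{proof}

The three items of Theorem \ref{thm:3} are now reduced to estimates on independent points. We shall use that the singular interaction of a pair does not change its distance. Namely,
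\begin{equation}
\label{Z}
V_i-V_j=\frac2NK(x_i-x_j)+Z_{ij}\,,\qquad(x_i-x_j)\cdot K(x_i-x_j)=0\,,
\end{equation}
where
\[
\begin{split}
Z_{ij}={}&\frac{H'(x_i,x_j)-H'(x_j,x_i)}N+\frac1N\sum_{k\ne i,j}\big(H(x_i,x_k)-H(x_j,x_k)\big)\\
&+\Big(\frac\beta{r_i}-\frac\beta{r_j}+\frac{w_i(r_i)-w_j(r_j)}N\Big)e_1\,.
\end{split}
\]

\begin{proof}[Proof of item (1)]
Let $Y=\sum_{i\ne j}d_{ij}^{-1/2}$. By \eqref{Z} and \eqref{Hb},
\[
|\dot Y|\le C\sum_{i\ne j}d_{ij}^{-3/2}\Big(\Lg(d_{ij})+\frac1N\sum_{k\ne i,j}\big(d_{ik}^{-1}+d_{jk}^{-1}\big)\Big)\,.
\]
These singularities are integrable in the plane, so the right side has $\bb E_t$-mean at most $CN^2$. Also $\bb E\,Y(0)\le CN^2$. By Proposition \ref{prop:transfer}, $\max_{[0,T]}Y\le N^{5/2}$ with probability tending to one. This implies $d_{ij}\ge N^{-5}$.
\end{proof}

\begin{proof}[Proof of item (2)]
We work on the event of item (1). The norm of $DV$ is typically of order $N$, because of the closest pairs. But such a pair rotates almost rigidly, and produces a shear rather than an exponential growth. We therefore use a norm which gives more weight to variations of the distances,
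\[
Q^2=|\bs h|^2+\lambda^2\sum_{i\ne j}p_{ij}^2\,,\qquad p_{ij}=\frac{(x_i-x_j)\cdot(h_i-h_j)}{d_{ij}^2}\,,\qquad\lambda=N^{-3/4}\,.
\]
For $N$ large, $|\bs h|\le Q\le N^6|\bs h|$. Set
\[
\mc D_2=\sum_{i\ne j}d_{ij}^{-2}\,,\qquad\mc D_3=\sum_{i\ne k}d_{ik}^{-2}\Big(\sum_{j\ne i,k}d_{ij}^{-2}\Big)^{1/2}\,.
\]

We first estimate the variation of $|\bs h|^2$. The matrix $DK$ is even, and for $h\in\bb R^2$ it satisfies $h\cdot DK(x)h=(h\cdot x^\perp)(h\cdot x)/(\pi|x|^4)$. Symmetrizing in $i,j$, and using \eqref{Hb} for the terms with $H'$, we get
\[
\frac{\rmd}{\rmd t}|\bs h|^2\le\frac CN\,|\bs h|\sum_{i\ne j}\frac{|p_{ij}|}{d_{ij}}+C|\bs h|^2\Big(1+\frac1N\max_i\sum_{j\ne i}d_{ij}^{-1}\Big)\,.
\]
By the Cauchy--Schwarz inequality,
\begin{equation}
\label{dh}
\frac{\rmd}{\rmd t}|\bs h|^2\le C\big(1+N^{-1/4}\mc D_2^{1/2}\big)\,Q^2\,.
\end{equation}

Next, $p_{ij}$ is the derivative of $\log d_{ij}$ in the direction $\bs h$. Hence $\dot p_{ij}$ is the derivative in that direction of $\frac{\rmd}{\rmd t}\log d_{ij}$, which by \eqref{Z} equals $(x_i-x_j)\cdot Z_{ij}/d_{ij}^2$. Eq.~\eqref{Hb} gives
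\[
|H(x_i,x_k)-H(x_j,x_k)|\le C\,d_{ij}\big(d_{ik}^{-2}+d_{jk}^{-2}\big)\,.
\]
Indeed, this is the mean value theorem if $d_{ij}\le d_{ik}/2$, and follows from $|H|\le C/d$ otherwise. Since $\Lg(d_{ij})\le C\log N$, we obtain
\[
\begin{split}
|\dot p_{ij}|&\le C\Big(\frac{|Z_{ij}|\,|\bs h|}{d_{ij}^2}+\frac{|DZ_{ij}\,\bs h|}{d_{ij}}\Big)\\
&\le C|\bs h|\Big(\frac1{d_{ij}}+\frac{\log N}{Nd_{ij}^2}+\frac1{Nd_{ij}}\sum_{k\ne i,j}\big(d_{ik}^{-2}+d_{jk}^{-2}\big)\Big)\,.
\end{split}
\]
By Minkowski's inequality,
\begin{equation}
\label{dp}
\Big(\sum_{i\ne j}\dot p_{ij}^2\Big)^{1/2}\le C|\bs h|\Big(\mc D_2^{1/2}+\frac{\mc D_2\log N+\mc D_3}N\Big)\,.
\end{equation}

Eqs.~\eqref{dh} and \eqref{dp} give $\dot Q\le C\,\Gamma Q$, where
\[
\Gamma=1+N^{-1/4}\mc D_2^{1/2}+N^{-7/4}\big(\mc D_2\log N+\mc D_3\big)\,.
\]
On the event of item (1) we may replace each $d_{ij}$ in $\Gamma$ by $\max(d_{ij},N^{-5})$. After this replacement, the $\bb E_t$-mean of $d_{ij}^{-2}$ conditioned on $x_i$ is at most $C\log N$. By independence and Jensen's inequality,
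\[
\bb E_t\mc D_2\le CN^2\log N\,,\qquad\bb E_t\mc D_3\le CN^{5/2}(\log N)^{3/2}\,,
\]
so that $\bb E_t\Gamma\le CN^{3/4}(\log N)^{3/2}$. By Proposition \ref{prop:transfer}, $\int_0^T\Gamma\le N^{4/5}$ with probability tending to one. Then $|\bs h(t)|\le N^6\exp(CN^{4/5})\,|\bs h(t')|$, which proves item (2) for $N$ large.
\end{proof}

\begin{proof}[Proof of item (3)]
The field $v$ is Lipschitz on the rectangle. By Gronwall's inequality,
\[
\sup_{t\in[0,T]}|x_i(t)-X_t(\zeta^i)|\le C\int_0^T\!\rmd t\,|V_i(\bs x(t))-v(x_i(t),t)|\,.
\]
Up to an error $C/N$, the difference $V_i-v(x_i)$ equals $N^{-1}\sum_{j\ne i}(H(x_i,x_j)-u(x_i))$. Under $\bb E_t$, conditionally on $x_i$, these terms are independent and centered.

We split $H$ according to whether $d_{ij}\le N^{-1/2}$ or not, and we center the two parts separately. The near part has first absolute moment at most $CN^{-1/2}$. The far part has variance at most $C\log N$. Hence $\bb E_t|V_i-v(x_i)|\le C(\log N/N)^{1/2}$. We conclude by Proposition \ref{prop:transfer}, applied to $\mc F_N=N^{-1}\sum_i|V_i-v(x_i)|$.
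\end{proof}

\section{Related problems}
\label{sec:5}

\subsection{More general data}

The shape of the cores enters in Lemma \ref{lem:moment}. For a general bounded core, $\mc E^*-\mc E$ is of order one. The energy then allows a fraction of order $1/|\log\eps|$ of each ring to leave the core, and this is too much to compare the fluid with \eqref{ode}. We do not know whether Theorem \ref{thm:1} holds for such cores.

Randomness enters only through Theorem \ref{thm:3}. The proof of Theorem \ref{thm:1} applies to any configuration with the properties listed there. Whether the limit holds for all configurations with small modulated energy is open. So is the case of rings of both signs, or with different values of $a$. Such rings would stream through each other, and one expects a kinetic equation in place of \eqref{limit}.

\subsection{Viscosity and vortex sheets}

In a fluid of viscosity $\nu$, a circular filament acquires a Gaussian core of size $\sqrt{\nu t}$ \cite{GS}. It is natural to conjecture that $N\sim|\log\nu|$ filaments of circulation $1/N$ again give \eqref{hvbk} as $\nu\to0$.

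In Corollary \ref{cor:1} the initial velocities converge only weakly in $L^2$. The corollary thus shows that the energy bound and the sign of the vorticity do not suffice to pass to the limit in \eqref{euler}. It does not decide whether a tension can arise from strongly convergent data, which is the remaining question for the existence of axisymmetric vortex sheets.

\appendix

\section{Proof of some technical results}
\label{app:a}

\begin{proof}[Proof of Lemma \ref{lem:kernel}]
With $\sigma=|x-x'|^2/(rr')$ we have $S=\frac{\sqrt{rr'}}{2\pi}Q_{1/2}(1+\sigma/2)$, where $Q_{1/2}$ is the Legendre function of the second kind. Its classical expansion, see, e.g., \cite{Fr,GS}, is
\[
Q_{1/2}(1+\sigma/2)=-\tfrac12A_0(\sigma)\log\sigma+B_0(\sigma)\,,
\]
with $A_0,B_0$ smooth on $[0,\infty)$, $A_0(0)=1$ and $B_0(0)=\log8-2$. This gives \eqref{AB}. Consequently
\[
H'=\Big(\frac Ar-1\Big)K(x-x')-\frac{\log|x-x'|}{2\pi r}\,\nabla^\perp A+\frac{\nabla^\perp B}r\,.
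\]
Since $A/r-1$ is smooth and vanishes on the diagonal, \eqref{Hb} follows. The first bound in \eqref{Sb} is immediate from \eqref{AB}. For the second, let $\partial=\partial_{y_2}+\partial_{y_2'}=r^{-1}\partial_r+r'^{-1}\partial_{r'}$. Then
\begin{equation}
\label{dS}
\partial S=-\frac{\partial A}{2\pi}\log|x-x'|+\frac A{2\pi}\,\frac{(r-r')^2}{rr'|x-x'|^2}+\partial B\,,
\end{equation}
while $(\partial_{y_1}+\partial_{y_1'})S=0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:local}]
Let $\bar r=(r+r')/2$. This is a smooth function of $(\xi,\xi',R)$, equal to $R$ at $\xi=\xi'=0$. Since $r-r'=(y_2-y_2')/\bar r$,
\begin{equation}
\label{dist}
|x-x'|^2=\frac{d^2}R\Big(\cos^2\vartheta+\frac{R^2}{\bar r^2}\sin^2\vartheta\Big)\,,\qquad(r-r')^2=\frac{R\,d^2}{\bar r^2}\sin^2\vartheta\,.
\end{equation}
Inserting this in \eqref{AB} we get \eqref{S1}, with
\[
S_1=a_1(\xi,\xi';R)\log d+a_2(\xi,\xi',\vartheta;R)\,.
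\]
Here $a_1,a_2$ are smooth and vanish at $\xi=\xi'=0$, for all $\vartheta$ and $R$. The bounds \eqref{S1b} follow, because $d\le\varrho$ and because $\nabla_\xi+\nabla_{\xi'}$ annihilates $d$ and $\vartheta$.

By \eqref{AB}, on the diagonal $\partial A=1/r$ and $\partial B=(\log(8r)-1)/(2\pi r)$. Hence \eqref{dS} and \eqref{dist} give, up to an error at most $C\varrho\Lg(d)$,
\[
R\,\partial S=G(\xi-\xi')+\frac1{2\pi}\Big(\frac32\log R+\log8-1+\sin^2\vartheta\Big)\,.
\]
This is \eqref{DS}, since $2\pi F'(R)=\frac32\log R+\log8-\frac12$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:limit}]
The velocity generated by a vorticity $rq$ satisfies
\[
|u_r|\le Cr\big(\|q\|_{L^1(r\,\rmd x)}+\|q\|_{L^\infty}\big)\,,
\]
see \cite{Da}. Any field of the form $u+\beta e_1/r$ preserves $r\,\rmd x$, and hence these two norms. The drift has no radial component.

Consider the usual iteration, in which each approximation of $q$ is transported by the field built from the previous one. By the above, for $t\le T$ all the supports stay in a strip $r_-\le r\le r_+$, with $r_->0$. The vorticities and the velocities are then uniformly bounded, so the supports stay in a fixed rectangle of $\Pi$.

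On this rectangle the drift is smooth, and by \eqref{Hb} the kernel $H$ obeys the same bounds as the planar one. The planar proof \cite[Chapter 2]{MP} therefore applies, and gives a unique solution with H\"older continuous flow. Since $\dv(r^{-1}\nabla\Psi)=-\omega$, Schauder estimates and the equation for the flow alternately raise the regularity, up to $C^\infty$. Finally $q=g^2$, because $q$ is transported.
\end{proof}

\end{document}
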